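\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rk}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Qcal}{\mathcal Q}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\ind}{\mathbf 1}
\newcommand{\off}{\text{ off }}
\newcommand{\vep}{\varepsilon}
\newcommand{\Piic}{\mathbb P_{\mathsf{IIC}}}

\begin{document}

\title[Uniqueness of the incipient infinite cluster]{Uniqueness of the incipient infinite cluster in the mean-field and long-range regimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

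\begin{abstract}
We prove that critical percolation on $\Zd$, conditioned on a connection from the origin to an arbitrary distant set, converges to one and the same incipient infinite cluster (IIC) measure in two settings. The first is any finite-range or long-range model that satisfies the triangle condition; no small parameter, pointwise two-point bound or one-arm estimate is assumed. The second is the effectively long-range regime. It contains every long-range model with parameter $0<\alpha<1$, in every dimension, and therefore models whose exponents are not mean-field. Both results follow from a Liouville theorem: up to a constant factor, there is only one $\sigma$-finite measure under which the edges are independent and critical and yet an infinite cluster exists.
\end{abstract}

\maketitle

\section{Introduction and main results}

Critical nearest-neighbor percolation on $\Zd$ has no infinite cluster. This is now known for all $d\ge2$, through the recent proofs of an inequality proposed by Kozma and Nitzan \cite{KNi} (see \cite{Gou} for an account). One can still force the cluster of the origin to reach very far and ask what is seen near the origin. The limit, when it exists, is called the \emph{incipient infinite cluster} (IIC).

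Kesten \cite{Kes} constructed the IIC in the plane, and J\'arai \cite{Jar} showed that many conditionings lead to it. In high dimensions it was constructed with the lace expansion by van der Hofstad and J\'arai \cite{HJ}. Heydenreich, van der Hofstad and Hulshof \cite{HHH} extended their work to long-range models and to the one-arm conditioning, under several assumptions. This paper improves on these results, and on the later ones described below, in three ways:
\begin{enumerate}
\item We show that the triangle condition alone implies that the constructions of \cite{HHH} converge and agree. The same holds for conditioning on any distant set, and for the construction from the supercritical side.
\item We construct the IIC throughout the effectively long-range regime, including below the upper critical dimension, where the triangle condition fails.
\item We characterize the IIC without reference to any limiting scheme.
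\end{enumerate}

\subsubsection*{Bond percolation on $\Zd$.}
Let $D$ be a probability distribution on $\Zd\setminus\{0\}$ that is invariant under permutations and sign changes of the coordinates, with $D(e_1)>0$. We consider two classes of models. The model is \emph{finite-range} if $D$ has finite support. It is \emph{long-range with parameter} $\alpha>0$ if $D(x)\asymp|x|^{-d-\alpha}$ for $x\ne0$. The edges are the pairs $\{x,y\}$ with $D(x-y)>0$. Under $\P_p$ they are open independently, with probabilities $pD(x-y)$.

We write $\Ccal(x)$ for the cluster of $x$, $\Ccal=\Ccal(0)$, and $x\conn\infty$ if $\Ccal(x)$ is infinite. A connection \emph{off} $X$ is one that uses no vertex of $X$. Let $Q_r=\{x\in\Zd:|x|\le r\}$, $\chi(p)=\E_p|\Ccal|$ and $p_c=\sup\{p:\chi(p)<\infty\}$. We assume that the transition is nontrivial, that is, $p_c\|D\|_\infty<1$. We abbreviate
\[
\P=\P_{p_c},\qquad p_{xy}=p_cD(x-y),\qquad \tau(x)=\P(0\conn x),\qquad J(x)=-\log(1-p_cD(x)).
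\]
Thus $\P$ is also the critical measure, at $\beta=1$, of the family with edge probabilities $1-e^{-\beta J}$, which several of our references use. Constants $c,C$ depend only on the model.

We use that $\chi(p)\uparrow\chi(p_c)=\infty$ as $p\uparrow p_c$ \cite{AN}, that $\P_p(0\conn\infty)>0$ for $p>p_c$ \cite{AB}, and that \cite{DT}
\begin{equation}\label{e:SL}
\sum_{x\in\Lambda,\,y\notin\Lambda}\P(0\conn x\text{ in }\Lambda)\,p_{xy}\ge1\qquad\text{for every finite }\Lambda\ni0 .
\end{equation}

\subsubsection*{Mean-field and effectively long-range behavior.}
Our first condition is the \emph{triangle condition}
\begin{equation}\tag{T}\label{T}
\nabla:=(\tau*\tau*\tau)(0)<\infty .
\end{equation}
It implies \cite{AN,BA,Hut22a} that, for all $x\in\Zd$, $p<p_c$ and $m\ge1$,
\begin{equation}\label{e:MF}
(\tau*\tau*\tau)(x)\le\nabla,\qquad \chi(p)\le\frac{C}{p_c-p},\qquad \P(|\Ccal|\ge m)\le\frac{C}{\sqrt m}.
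\end{equation}

For a long-range model and $r\ge1$, let $J_r=(J-r^{-d-\alpha})_+$. The \emph{truncated model} has edge probabilities $1-e^{-J_r}$. It is subcritical, and its range is at most $Cr$. Let $\tau_r$ be its two-point function and $\chi_r=\sum_x\tau_r(x)$. Our second condition says that the truncation is felt on the scale on which it is made:
\begin{equation}\tag{CL}\label{CL}
\alpha<d\qquad\text{and}\qquad\sum_{x\in\Zd}|x|^d\,\tau_r(x)\le Cr^d\chi_r\quad\text{for all }r\ge1 .
\end{equation}
Hutchcroft \cite{HutII} defines the \emph{effectively long-range regime} by requiring the corresponding bound for all moments. We also use his theorem \cite{Hut22b} that every long-range model with $\alpha<d$ satisfies
\begin{equation}\label{e:Hut}
\sum_{x\in Q_r}\tau(x)\le Cr^\alpha\qquad\text{for all }r\ge1 .
\end{equation}
Either condition implies $\P(0\conn\infty)=0$, by \eqref{e:MF} in the first case and by \cite{Ber,Hut22b} in the second.

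\subsubsection*{The incipient infinite cluster.}
Three limiting schemes are studied in \cite{HHH}:
\begin{equation}\label{e:three}
\lim_{p\uparrow p_c}\frac1{\chi(p)}\sum_{x\in\Zd}\P_p(A,\,0\conn x),\qquad
\lim_{|x|\to\infty}\P(A\mid0\conn x),\qquad
\lim_{r\to\infty}\P(A\mid0\conn Q_r^c),
\end{equation}
where $A$ is a cylinder event. The first limit is shown there to exist when $\nabla$ is sufficiently close to $1$. The second needs, in addition, first-order asymptotics of $\tau$. The third needs first-order asymptotics of the one-arm probability; with bounds up to constants it is obtained along a subsequence.

Some of these inputs have since been supplied. Chen and Sakai \cite{CS} found the asymptotics of $\tau$ for a class of spread-out long-range models, and Hulshof \cite{Hul} found the long-range one-arm exponent. First-order one-arm asymptotics for finite-range models in high dimensions were obtained in \cite{BRH,CCFK}. The closest earlier result to ours is due to Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS}. They construct the IIC for arbitrary distant targets and obstacles, and as $p\downarrow p_c$, for finite-range models with $d>6$ and $\tau(x)\asymp|x|^{2-d}$. Outside the mean-field regime, the constructions for Bernoulli percolation on $\Zd$ and its subgraphs that we know of are those in the plane and on slabs \cite{Kes,BS}.

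\begin{theorem}[Existence of the IIC for arbitrary targets]\label{th:main}
Assume \eqref{T} or \eqref{CL}. There is a probability measure $\Piic$ with the following property. Let $p_n\to p_c$, and let $V_n,O_n\subseteq\Zd$ be sets whose distance from the origin tends to infinity, with $\P_{p_n}(0\conn V_n\off O_n)>0$. Then for every cylinder event $A$ and every $z\in\Zd$,
\[
\lim_{n\to\infty}\P_{p_n}(A\mid0\conn V_n\off O_n)=\Piic(A)
\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{\P_{p_n}(z\conn V_n\off O_n)}{\P_{p_n}(0\conn V_n\off O_n)}=1 .
\]
\end{theorem}

\begin{cor}[The classical constructions]\label{cor:classical}
Assume \eqref{T} or \eqref{CL}. For every cylinder event $A$, the three limits in \eqref{e:three} and $\lim_{p\downarrow p_c}\P_p(A\mid0\conn\infty)$ exist and equal $\Piic(A)$.
\end{cor}

\begin{theorem}[Models that are covered]\label{th:models}
Theorem \ref{th:main} and Corollary \ref{cor:classical} hold, with no further hypothesis, for
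\begin{enumerate}[(i)]
\item the nearest-neighbor model with $d\ge11$, sufficiently spread-out finite-range models with $d>6$, and sufficiently spread-out long-range models with $d>3(2\wedge\alpha)$;
\item every long-range model with $0<\alpha<1$, in every dimension $d\ge1$;
\item the models with $D(x)$ proportional to $(L+|x|)^{-d-\alpha}$, for any $L\ge0$, if $\alpha<d/3$ or $\alpha=d/3<2$.
\end{enumerate}
\end{theorem}

For the finite-range models in (i), the convergence to $\Piic$ is essentially the result of \cite{CCHS}, and what is new is that \eqref{T} suffices. For long-range models we know of no earlier result for general targets, or without a small parameter. Part (ii) includes $d=1$ with $1/3<\alpha<1$ and $d=2$ with $2/3<\alpha<1$. There the cluster volume has tail exponent $(d-\alpha)/(d+\alpha)$ rather than $1/2$ \cite{HutII}.

\subsubsection*{Incipient measures.}
Dividing $\P$ by the probability of a distant connection suggests the following notion. Similar infinite measures are used for the contact process in \cite{Swa}.

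\begin{defn}\label{def:inc}
A measure $\mu$ on edge configurations is \emph{incipient} if
\begin{enumerate}[(a)]
\item $\mu$-almost every configuration has an infinite cluster, and the \emph{intensity} $h(x):=\mu(x\conn\infty)$ is finite for every $x$;
\item for every edge $e=\{x,y\}$ and every event $A$ that does not depend on $e$,
\[
(1-p_{xy})\,\mu(A,\ e\text{ open})=p_{xy}\,\mu(A,\ e\text{ closed}).
\]
\end{enumerate}
\end{defn}

\begin{theorem}[Liouville theorem]\label{th:unique}
Assume \eqref{T} or \eqref{CL}. There is exactly one incipient measure $\mu$ with $h(0)=1$. It is translation invariant, and $\Piic=\mu(\,\cdot\,\cap\{0\conn\infty\})$.
\end{theorem}

Under \eqref{T}, we prove that an inequality between the intensities of two incipient measures forces an inequality between the measures. This is a reversal of the Simon--Lieb inequality, in the spirit of Panis and Schapira \cite{PS}, who assume pointwise bounds on $\tau$. The difficulty is that $h$ is not known to be bounded. We overcome it with an entropy estimate over many scales, and conclude by an argument of Choquet--Deny type \cite{CD}. Under \eqref{CL}, we show that long edges force all incipient measures to share a common component.

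\begin{rk}
It is conjectured in \cite{HHH} that the first two limits in \eqref{e:three} exist and agree in every dimension. We do not prove this. The nearest-neighbor model with $3\le d\le10$ remains open, and for $d\le6$ it is not expected to satisfy \eqref{T}. Sections \ref{s:inc} and \ref{s:exist} use only that $\P(0\conn\infty)=0$, so they reduce the conjecture to the uniqueness statement of Theorem \ref{th:unique}.
\end{rk}

The rest of the paper is arranged as follows:
\begin{enumerate}
\item Section \ref{s:inc} develops the basic properties of incipient measures.
\item Section \ref{s:exist} proves Theorem \ref{th:main} and Corollary \ref{cor:classical}, subject to uniqueness.
\item Sections \ref{s:T} and \ref{s:CL} prove uniqueness under \eqref{T} and under \eqref{CL}.
\item Section \ref{s:models} proves Theorem \ref{th:models}.
\end{enumerate}

\section{Incipient measures}\label{s:inc}

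In this section $\P(0\conn\infty)=0$, and $\mu$ is an incipient measure with intensity $h$. We write $\mu[f]=\int f\,d\mu$. All paths are self-avoiding. An \emph{elementary event on} a finite set $\Lambda$ is an event that prescribes the states of the edges with both endpoints in $\Lambda$. Every cylinder event is a finite disjoint union of these.

\subsection{Independence and correlation inequalities}

\begin{lemma}[Independence]\label{l:prod}
Almost everywhere, each vertex has finitely many open edges. If $F$ is a set of edges that all touch one finite set of vertices, then $\mu$ is the product of the law of $\omega_F$ under $\P$ and a $\sigma$-finite measure on the remaining edges.
\end{lemma}

\begin{proof}
The event that $x$ has infinitely many open edges is contained in $\{x\conn\infty\}$ and depends on no single edge. The restriction of $\mu$ to it is therefore a finite measure satisfying (b), hence a multiple of $\P$. The event is $\P$-null, so the restriction vanishes.

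It follows that $\omega_F$ almost everywhere takes one of the countably many values $\eta$ with finitely many open edges. Repeated use of (b) gives
\[
\mu(\omega_F=\eta,\ \omega_{F^c}\in B)=\P(\omega_F=\eta)\,\frac{\mu(\omega_F=0,\ \omega_{F^c}\in B)}{\P(\omega_F=0)}.\qedhere
\]
\end{proof}

\begin{lemma}[Harris and BK inequalities]\label{l:BK}
Let $f,g\ge0$ be increasing functions, where $f$ is an increasing limit of increasing functions of finitely many edges. Let $A,B$ be increasing events, where $A$ is always witnessed by finitely many open edges. Then
\[
\mu[fg]\ge\E[f]\,\mu[g]\qquad\text{and}\qquad\mu(A\circ B)\le\P(A)\,\mu(B).
\]
\end{lemma}

\begin{proof}
Suppose that $f$ and $A$ depend on a finite set $F$. Fix $\omega_{F^c}$, apply the usual inequalities \cite{Gri} to $\omega_F$, and integrate using Lemma \ref{l:prod}. The general case follows by monotone convergence.
\end{proof}

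In particular,
\begin{equation}\label{e:harris}
h(x)\ge\tau(x-y)\,h(y).
\end{equation}
Moreover, $\mu(\{x\conn\infty\}\circ\{y\conn\infty\})\le\P(|\Ccal|\ge m)\,h(y)$ for every $m$. So almost everywhere there are no two edge-disjoint infinite open paths, and the infinite cluster is unique.

\begin{lemma}[A criterion for uniqueness]\label{l:sing}
If $\mu\ll\mu'$ are incipient, then $d\mu/d\mu'$ has a version that is unaffected by changing finitely many edges. The restriction of an incipient measure to a level set of this version is incipient. If no two nonzero incipient measures are mutually singular, then any two are proportional.
\end{lemma}

\begin{proof}
By (b), flipping an edge changes $\mu$ and $\mu'$ by the same positive density. So $d\mu/d\mu'$ is almost everywhere invariant under each flip. The finite flips form a countable group that preserves null sets, which gives an invariant version. Restriction to an invariant set preserves (a) and (b).

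For the last claim let $\phi=d\mu/d(\mu+\mu')$. For each $t$, the restrictions of $\mu+\mu'$ to $\{\phi>t\}$ and $\{\phi\le t\}$ are incipient and mutually singular, so one of them vanishes. Hence $\phi$ is constant.
\end{proof}

\subsection{Bounds on the intensity}
Let $m_\ell(p)$ be the expected size under $\P_p$ of the cluster of the origin in $Q_\ell$. The next lemma controls long edges. We need it both before and after passing to the limit.

\begin{lemma}[Long edges]\label{l:long}
Consider a long-range model, and let $\ell\ge1$ and $R\ge2\ell$ satisfy $\ell^d\le R^\alpha$. Let either $u=h$ and $p=p_c$, or $u(y)=\P_p(y\conn V\off O)$ with $p\ge p_c/2$ and $V,O\subseteq Q_\ell^c$. Then
\[
\sum_{|y|>R}D(y)u(y)\le\frac{Cu(0)}{m_\ell(p)}+CR^{-\alpha}\sum_{z\in Q_\ell}u(z).
\]
\end{lemma}

\begin{proof}
We treat $u=h$. The other case is identical, with $\P_p$ in place of $\mu$. Let $X$ be the cluster of the origin in $Q_\ell$, let $U=\{y\notin Q_R:y\conn\infty\off Q_\ell\}$, and let $Z=\sum_{y\in U}D(y)$. Then $|X|Z\le C\ell^dR^{-\alpha}\le C$. By Lemma \ref{l:prod}, $X$, $U$ and the edges between $Q_\ell$ and $Q_R^c$ are independent.

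We have $D(y-x)\ge cD(y)$ for $x\in Q_\ell$ and $y\notin Q_R$. So, given $X$ and $U$, an open edge joins them with probability at least $1-e^{-c|X|Z}\ge c'|X|Z$. Thus $h(0)\ge c'm_\ell(p_c)\,\mu[Z]$. Finally, $h(y)\le\mu(y\in U)+\sum_{z\in Q_\ell}h(z)$ for $y\notin Q_R$. Multiply by $D(y)$ and sum.
\end{proof}

\begin{lemma}[Polynomial growth]\label{l:poly}
There are $C,\delta>0$ such that every incipient measure with $h(0)=1$ satisfies
\[
h(x)\le C(1+|x|)^C\qquad\text{and}\qquad\sum_xD(x)h(x)^{1+\delta}\le C .
\]
\end{lemma}

\begin{proof}
Suppose that the model is finite-range. By \eqref{e:SL} for $\Lambda=[-n,n]^d$ and by symmetry, there is $y$ with $|y_1-n|\le C$ and $\tau(y)\ge cn^{-d}$. By reflection and the Harris inequality, $\tau(2y_1e_1)\ge\tau(y)^2$. The Harris inequality then gives $\tau(me_1)\ge cm^{-2d}$ for all $m\ge1$, and $\tau(x)\ge c(1+|x|)^{-2d^2}$ for all $x$. Both claims follow from \eqref{e:harris}.

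For a long-range model, \eqref{e:harris} gives $h(x)\le C(1+|x|)^{d+\alpha}$. As in \cite{BB}, we sum \eqref{e:SL} over $\Lambda=Q_1,\dots,Q_\ell$. An edge $\{x,y\}$ leaves at most $(|x-y|+1)\wedge\ell$ of these balls, so
\[
\ell\le Cm_\ell(p_c)\sum_yD(y)\big((|y|+1)\wedge\ell\big)\le Cm_\ell(p_c)\,\ell^{1-a},\qquad a=\tfrac12(1\wedge\alpha).
\]
Apply Lemma \ref{l:long} with $\ell=\lceil R^\vep\rceil$ and $\vep$ small. It gives $\sum_{|y|>R}D(y)h(y)\le CR^{-\vep'}$ for some $\vep'>0$. Summing over dyadic $R$ proves the second claim when $\delta(d+\alpha)<\vep'$.
\end{proof}

\section{Existence of the IIC in various constructions}\label{s:exist}

\subsection{Subsequential limits}

\begin{prop}[Limit points are incipient]\label{p:limit}
Assume $\P(0\conn\infty)=0$, and let $p_n,V_n,O_n$ be as in Theorem \ref{th:main}. There are a subsequence and an incipient measure $\mu$ with $h(0)=1$ such that, for all cylinder events $A$ and all $x$,
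\[
\frac{\P_{p_n}(A,\ x\conn V_n\off O_n)}{\P_{p_n}(0\conn V_n\off O_n)}\longrightarrow\mu(A,\ x\conn\infty).
\]
\end{prop}

\begin{proof}
Let $\sigma_x$ be the indicator of $\{x\conn V_n\off O_n\}$. Let $\mu_n$ be the law of $(\omega,\sigma)$ under $\P_{p_n}$, divided by $\P_{p_n}(\sigma_0=1)$, and put $h_n(x)=\mu_n(\sigma_x=1)$. Opening a fixed path from $0$ to $x$ shows that $\limsup_nh_n(x)<\infty$. The sets $\{\sigma_x=1\}$ are compact and open in the product topology. So along a subsequence the $\mu_n$ converge weakly on each of them to a measure $\mu$ on $\{\sigma\ne0\}$. We claim that
\begin{equation}\label{e:sigma}
\sigma_x=\ind\{x\conn\infty\}\qquad\mu\text{-almost everywhere}.
\end{equation}

Let $E$ be the event that the cluster of $x$ in $Q_R$ has at least $m$ vertices. For large $n$, on $E\cap\{\sigma_x=0,\sigma_y=1\}$ this cluster is disjoint from the path from $y$ to $V_n$. By the BK inequality,
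\[
\mu(E,\ \sigma_x=0,\ \sigma_y=1)\le\P(|\Ccal|\ge m)\,\mu(\sigma_y=1).
\]
Letting $R\to\infty$ and then $m\to\infty$ shows that $x\conn\infty$ implies $\sigma_x=1$.

Conversely, fix a finite $\Lambda\ni x$ and a large $R$. Let $E'$ be the event that $\sigma_x=1$ and the cluster of $x$ in $Q_R$ is contained in $\Lambda$. For large $n$, on $E'$ the path from $x$ to $V_n$ first leaves $\Lambda$ by an edge that ends outside $Q_R$. For large $R$ this is impossible in a finite-range model. In a long-range model, the BK inequality and Lemma \ref{l:long} give, for fixed $\ell$ and large $R$,
\[
\mu(\sigma_x=1,\ \Ccal(x)\subseteq\Lambda)\le\mu(E')\le C|\Lambda|\limsup_n\sum_{|y|>R}D(y)h_n(y)\le|\Lambda|\Big(\frac{C}{m_\ell(p_c)}+C_\ell R^{-\alpha}\Big).
\]
Let $R\to\infty$ and then $\ell\to\infty$. Since $m_\ell(p_c)\to\chi(p_c)=\infty$, this proves \eqref{e:sigma}.

So $\mu$ is a measure on edge configurations that satisfies (a). To check (b), let $\Lambda$ be finite and contain both endpoints of $e$. For large $n$, the event $H_\Lambda=\{\sigma_x=1\text{ for some }x\in\Lambda\}$ does not depend on $e$, as one sees from the last visit of a path to $\Lambda$. Hence $\mu_n$ satisfies (b), with $p_n$ in place of $p_c$, for $A\cap H_\Lambda$ whenever $A$ is a cylinder event not depending on $e$. Let $n\to\infty$, extend to all $A$ by the monotone class theorem, and let $\Lambda\uparrow\Zd$.
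\end{proof}

\subsection{Proof of the main results subject to uniqueness}
In Sections \ref{s:T} and \ref{s:CL} we prove the following.

\begin{prop}[No singular pairs]\label{p:ns}
Under \eqref{T} or \eqref{CL}, no two nonzero incipient measures are mutually singular.
\end{prop}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:unique} subject to Proposition \ref{p:ns}]
Proposition \ref{p:limit} with $V_n=Q_n^c$ and $O_n=\varnothing$ provides an incipient measure $\mu$ with $h(0)=1$. It is unique by Lemma \ref{l:sing}. Its translates are incipient, hence multiples of $\mu$, so $h$ is an exponential function. By Lemma \ref{l:poly}, $h\equiv1$, and $\mu$ is translation invariant. Every subsequential limit in Proposition \ref{p:limit} equals $\mu$, which proves Theorem \ref{th:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
The second and third limits in \eqref{e:three} are special cases of Theorem \ref{th:main}. Since the theorem holds for all sequences, for each $\vep>0$ there is $R$ such that
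\[
|\P_p(A\mid0\conn V)-\Piic(A)|\le\vep\qquad\text{whenever }|p-p_c|\le1/R\text{ and }\varnothing\ne V\subseteq Q_R^c .
\]
The first expression in \eqref{e:three} is an average of the probabilities $\P_p(A\mid0\conn x)$, in which the points of $Q_R$ have total weight at most $|Q_R|/\chi(p)\to0$. Finally, for $p>p_c$ we have $\P_p(A\mid0\conn\infty)=\lim_r\P_p(A\mid0\conn Q_r^c)$.
\end{proof}

\section{Comparison of incipient measures: proof of Proposition \ref{p:ns} under \eqref{T}}\label{s:T}

Throughout this section we assume \eqref{T}. Let $B_n$ and $S_n$ be the sets of vertices at graph distance at most $n$, and exactly $n$, from the origin in the open subgraph. For an incipient measure $\mu$ and an event $A$, put
\[
W_n(A)=\frac1n\sum_{x\in\Zd}\P(A,\ x\in B_n)\,h(x).
\]
This depends on $\mu$ only through $h$.

\begin{prop}[The intensity determines the measure up to a constant]\label{p:W}
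There is a constant $C$ such that, for every incipient $\mu$ and every elementary event $A$,
\[
\tfrac12\,\mu(A,\ 0\conn\infty)\le\liminf_{n\to\infty}W_n(A)\le C\mu(A,\ 0\conn\infty).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{p:ns} under \eqref{T}, subject to Proposition \ref{p:W}]
Let $\mu,\mu'$ be incipient with $h\le Kh'$ for some $K$. Proposition \ref{p:W} gives $\mu(A,0\conn\infty)\le2CK\mu'(A,0\conn\infty)$ for elementary events, and hence for all events. By translation the same holds with any vertex in place of $0$. Thus
\begin{equation}\label{e:ac}
h\le Kh'\quad\Longrightarrow\quad\mu\ll\mu'.
\end{equation}

Let $T$ be the translation by a unit vector $e$. The intensity of $T\mu$ is $h(\cdot-e)$, which is comparable to $h$ by \eqref{e:harris}. So $T\mu$ and $\mu$ are equivalent, for every incipient $\mu$. Let $N=\{dT\mu/d\mu>1+\vep\}$. By Lemma \ref{l:sing}, the restrictions $\mu_N$ and $\mu_{N^c}$ are incipient. Hence $T\mu_N$ is carried by $N$ and $T\mu_{N^c}$ by $N^c$, so that
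\[
T\mu_N=(T\mu)_N\ge(1+\vep)\mu_N .
\]
If $\mu_N\ne0$, its intensity grows exponentially in direction $-e$, which contradicts Lemma \ref{l:poly}. Therefore $T\mu\le\mu$. The same holds for $T^{-1}$, so $T\mu=\mu$. Thus every incipient measure has constant intensity, and any two nonzero ones are equivalent by \eqref{e:ac}.
\end{proof}

\subsection{Intrinsic balls and geodesics}
Let $G=\tau*\tau$. By \eqref{e:MF}, $G\le\tau*G\le\nabla$. Also $\tau\in\ell^2(\Zd)$, so $G(x)\to0$ as $|x|\to\infty$. We say that $u$ has an \emph{$n$-arm} in a subgraph if some vertex is at distance exactly $n$ from $u$ in its open subgraph. The next lemma is due to Kozma and Nachmias \cite{KN}, with the proof of the first bound taken from \cite{Sap}. We recall the arguments, which allow unbounded degrees.

\begin{lemma}\label{l:intr}
For $n\ge1$ we have $\E|B_n|\le Cn$. In any deterministic subgraph, any given vertex has an $n$-arm with probability at most $C/n$.
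\end{lemma}

\begin{proof}
Retaining each open edge with probability $n/(n+1)$ gives $\E|B_n|\le e\,\chi(np_c/(n+1))\le Cn$.

Let $a_n$ be the supremum of the $n$-arm probabilities. If a cluster has at most $\vep n^2$ vertices, there is a first $j\in[n,2n]$ with $|S_j|\le\vep n$. A $3n$-arm then requires $S_n\ne\varnothing$, and an $n$-arm from a vertex of $S_j$ in the unexplored graph. By \eqref{e:MF},
\[
a_{3n}\le\frac{C}{\sqrt\vep\,n}+\vep n\,a_n^2 .
\]
With $K$ large and $\vep=K^{-4/3}$, the bound $a_n\le K/n$ implies $a_{3n}\le K/(3n)$. Induction and monotonicity finish the proof.
\end{proof}

Enumerate $\Zd$. For $x\in\Ccal$, let $\Gamma_x$ be the lexicographically first open geodesic from $0$ to $x$. If $u$ lies on $\Gamma_x$, then $\Gamma_u$ is an initial segment of $\Gamma_x$, and we call $x$ a \emph{descendant} of $u$. So these paths form a tree. On $\{0\conn\infty\}$ the tree is infinite and locally finite, and we let $\Gamma=(\gamma_0,\gamma_1,\dots)$ be its lexicographically first ray. The edges touching $B_{t-1}$ determine $S_t$ and the paths $\Gamma_u$ for $u\in S_t$. The continuations of these paths avoid $B_{t-1}$.

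Let $A$ be an elementary event on $\Lambda$, and let $\gamma$ be a path. The event $\{\Gamma_x=\gamma\}$ is the intersection of $\{\gamma\text{ open}\}$ with a decreasing event. On it,
\begin{equation}\label{e:cover}
\Ccal\subseteq\bigcup_{w\in\gamma\cup\Lambda}\Ccal'(w),
\end{equation}
where $\Ccal'(w)$ is the cluster of $w$ formed by the edges that are neither in $\gamma$ nor inside $\Lambda$. Given $A$ and that $\gamma$ is open, these edges are independent with their usual law.

\begin{lemma}[Restricting the radius]\label{l:rad}
There is a power of two $L$ such that, for every elementary event $A$, all sufficiently large $n$ (depending on $A$), and all $x$,
\[
\P(A,\ x\in B_n,\ S_{Ln}=\varnothing)\ge\tfrac12\,\P(A,\ x\in B_n).
\]
\end{lemma}

\begin{proof}
Let $A$ be an elementary event on $\Lambda$, let $n\ge|\Lambda|$, and condition on $A\cap\{x\in B_n\}$. Condition also on $\Gamma_x$. By \eqref{e:cover}, the Harris and Markov inequalities, and \eqref{e:MF}, the probability that $|\Ccal|>Kn^2$ is at most
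\[
\frac{n+1+|\Lambda|}{Kn^2}\;\E\big[|\Ccal|\wedge Kn^2\big]\le\frac{C}{\sqrt K}.
\]

If $|\Ccal|\le Kn^2$, there is a first $j\in[n,2n]$ with $|S_j|\le Kn$. Condition now on $A$ and on the edges touching $B_{j-1}$, which determine whether $x\in B_n$. Let $L\ge4$ and $m=Ln/4$. If $S_{Ln}\ne\varnothing$, a geodesic from the origin continues for at least $2m$ steps after time $j$. There are two cases.
\begin{itemize}
\item It avoids $\Lambda$ for the first $m$ of these steps. Then a vertex of $S_j$ has an $m$-arm in the complement of $B_{j-1}\cup\Lambda$, which has conditional probability at most $CKn/m$.
\item It visits $\Lambda$ during these steps. Then a vertex of $\Lambda$ has an $m$-arm in the complement of $B_{j-1}$, which has conditional probability at most $C|\Lambda|/(m\P(A))$.
\end{itemize}
Altogether,
\[
\P(S_{Ln}\ne\varnothing\mid A,\ x\in B_n)\le\frac C{\sqrt K}+\frac{CK}{L}+\frac{C|\Lambda|}{n\P(A)} .
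\]
Choose first $K$, then $L$, then $n$ large.
\end{proof}

\subsection{The energy of the geodesic ray}
For a path $\gamma$, let
\[
U_j(\gamma)=\sum_{i=0}^jG(\gamma_j-\gamma_i).
\]

\begin{prop}[Bounded energy along a sequence of scales]\label{p:energy}
There is a constant $C$ such that, for every incipient $\mu$ and every event $A\subseteq\{0\conn\infty\}$,
\[
\liminf_{k\to\infty}\,2^{-k}\sum_{j=0}^{2^k}\mu\big[\ind_A\,U_j(\Gamma)\big]\le C\mu(A).
\]
\end{prop}

The unknown weight $h$ grows at most polynomially, so it can only tilt the law of $\Gamma$ by a bounded amount of entropy per dyadic scale. It therefore suffices to bound exponential moments of the energy without the weight. For this we use a percolation version of Khas'minskii's lemma \cite{Kha}. Put $\lambda=1/(4\nabla)$.

\begin{lemma}\label{l:khas}
For all $u,w\in\Zd$ and $n\ge1$,
\[
\E\sum_x\ \max_\pi\ \exp\Big(\lambda\sum_{v\in\pi}G(v-w)\Big)\le2\,\E|B_n|.
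\]
Here $\pi$ ranges over open paths from $u$ to $x$ of length at most $n$, and an empty maximum is zero.
\end{lemma}

\begin{proof}
Let $f(v)=e^{\lambda G(v-w)}-1\le2\lambda G(v-w)$. Then $\sum_v\tau(v-y)f(v)\le2\lambda\nabla=\frac12$ for every $y$. Expand $\prod_{v\in\pi}(1+f(v))$ as a sum over vertices $v_1,\dots,v_s$, listed in their order along $\pi$. The connections $u\conn v_1,\dots,v_{s-1}\conn v_s$, and a connection of length at most $n$ from $v_s$ to $x$, occur disjointly. By the BK inequality, the terms with a given $s\ge0$ contribute at most $2^{-s}\E|B_n|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:energy}]
We may assume $h(0)=1$ and $\mu(A)>0$. Let $t_0=0$, and let $t_k$, $k\ge1$, be independent and uniform on $I_k=\{2^{k-1},\dots,2^k-1\}$. We write $\mathbf E$ for the average over these times. Define
\[
Y_k(\gamma)=2^{-k}\sum_{j=t_{k-1}+1}^{t_k}U_j(\gamma),\qquad
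Z_k=\mathbf E\,\E\sum_{x\in S_{t_k}}\exp\Big(\lambda\sum_{l=1}^kY_l(\Gamma_x)\Big).
\]

\emph{Step 1: $Z_k\le C^k$.} Fix $t_1,\dots,t_{k-1}$ and write $t=t_{k-1}$. Condition on the edges touching $B_{t-1}$, and fix $u\in S_t$. Let $x\in S_{t_k}$ be a descendant of $u$, and write $\gamma=\Gamma_x$. Then
\[
Y_k(\gamma)=2^{-k}\sum_{i=0}^{t_k}a_i,\qquad\text{where }\ a_i=\sum_{j=i\vee(t+1)}^{t_k}G(\gamma_j-\gamma_i).
\]
There are at most $2^k$ values of $i$, so by convexity
\begin{equation}\label{e:convex}
e^{\lambda Y_k(\gamma)}\le1+2^{-k}\sum_{i=0}^{t_k}e^{\lambda a_i}.
\end{equation}
We sum \eqref{e:convex} over $t_k\in I_k$ and over the descendants $x\in S_{t_k}$ of $u$, and take conditional expectations. Each $x$ occurs for at most one value of $t_k$. Let $b=\E|B_{2^k}|\le C2^k$.
\begin{itemize}
\item The constant term contributes at most $b$.
\item If $i\le t$, then $w=\gamma_i$ is determined by the conditioning. By Lemma \ref{l:khas}, applied to the unexplored edges, the terms $e^{\lambda a_i}$ contribute at most $2b$ for each such $i$.
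\item If $i>t$, we condition further on the edges touching $B_{i-1}$. For each descendant $w\in S_i$ of $u$, Lemma \ref{l:khas} bounds the contribution of the descendants of $w$ by $2b$. The expected number of pairs $(i,w)$ with $i<2^k$ is at most $b$.
\end{itemize}
The total is at most $b+2^{-k}(2^k+b)\,2b\le C|I_k|$. Hence $Z_k\le CZ_{k-1}$, and $Z_0=1$.

\emph{Step 2: inserting the weight.} With $\delta$ as in Lemma \ref{l:poly}, we have
\begin{equation}\label{e:weight}
\E\sum_{x\in B_n}h(x)^{1+\delta}\le Cn^C .
\end{equation}
For a finite-range model this is immediate from that lemma. For a long-range model, a path of length at most $n$ from $0$ to $x\ne0$ contains an edge of length at least $|x|/n$. The BK inequality gives
\[
\P(x\in B_n)\le C(\E|B_n|)^2(|x|/n)^{-d-\alpha}\le Cn^CD(x),
\]
and \eqref{e:weight} again follows from Lemma \ref{l:poly}.

Let $\nu=\mu(\,\cdot\,\cap\{0\conn\infty\})$. The ray $\Gamma$ begins with $\Gamma_x$ for some $x\in S_t$, and $x\conn\infty$ off $B_{t-1}$. Decomposing over the values of $B_{t-1}$ and using Lemma \ref{l:prod}, we find for $\Psi\ge0$ that
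\[
\nu\big[\Psi(\gamma_0,\dots,\gamma_t)\big]\le\E\sum_{x\in S_t}\Psi(\Gamma_x)\,h(x).
\]
Put $\theta=\delta/(1+\delta)$. By H\"older's inequality, Step 1 and \eqref{e:weight},
\[
\mathbf E\,\nu\Big[\exp\Big(\theta\lambda\sum_{l=1}^kY_l(\Gamma)\Big)\Big]
\le Z_k^{\theta}\Big(\E\sum_{x\in B_{2^k}}h(x)^{1+\delta}\Big)^{1-\theta}\le C^k .
\]

\emph{Step 3: conclusion.} Jensen's inequality under $\nu(\cdot\mid A)$ now gives
\[
\theta\lambda\;\mathbf E\,\nu\Big[\sum_{l=1}^kY_l(\Gamma)\,\Big|\,A\Big]\le k\log C+\log\frac1{\nu(A)} .
\]
If $t_{l-1}<j\le t_l$, then $2^l\le4j$. So $\sum_{l\le k}Y_l\ge\sum_{j=1}^{2^{k-1}}U_j/(4j)$ for every choice of the times. With $u_j=\nu[U_j(\Gamma)\mid A]$, we obtain
\[
\sum_{l=0}^{k-1}2^{-l}\sum_{j=1}^{2^l}u_j\le2\sum_{j=1}^{2^{k-1}}\frac{u_j}{j}\le Ck+C\log\frac1{\nu(A)} .
\]
Divide by $k$ and let $k\to\infty$. Since $U_0=G(0)$ is a constant, this proves the proposition.
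\end{proof}

\subsection{Proof of Proposition \ref{p:W}}
Let $A$ be an elementary event on $\Lambda$.

\subsubsection*{The lower bound.}
Let $E_j$ be the event that $0\conn\infty$ and $\gamma_i\notin\Lambda$ for all $i\ge j$. These events increase to $\{0\conn\infty\}$. On $E_j$, some $x\in S_j$ is connected to infinity off $B_{j-1}\cup\Lambda$. By Lemma \ref{l:prod},
\[
\mu(A\cap E_j)\le\sum_x\P(A,\ x\in S_j)\,h(x).
\]
Averaging over $n/2<j\le n$ gives $\mu(A\cap E_{\lfloor n/2\rfloor})\le2W_n(A)$. Let $n\to\infty$.

\subsubsection*{The upper bound.}
For $X\subseteq\Zd$, let $g_y(X)=\mu(y\conn\infty\off X\cup\Lambda)$. This is decreasing in $X$ and vanishes if $y\in X\cup\Lambda$. If $X$ is finite and $x\in X$, an infinite path from $x$ has a last vertex $z$ in $X\cup\Lambda$. By Lemma \ref{l:BK},
\[
h(x)\le\sum_{z\in\Lambda}\tau(x-z)h(z)+\sum_{z\in X\setminus\Lambda}\ \sum_y\tau(x-z)\,p_{zy}\,g_y(X).
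\]
We apply this to $X=\Ccal$ under $\P$. Multiply by the indicator of $A\cap\{x\in B_n,S_{Ln}=\varnothing\}$, sum over $x$, and take expectations. By Lemma \ref{l:rad}, for large $n$,
\begin{equation}\label{e:exit}
\frac n2W_n(A)\le\sum_{z\in\Lambda}G(z)h(z)+\sum_{z\notin\Lambda}\ \sum_y\ \sum_{|\gamma|\le Ln}p_{zy}\,\E\Big[\ind_A\ind\{\Gamma_z=\gamma\}\,g_y(\Ccal)\sum_{x\in\Ccal}\tau(x-z)\Big].
\end{equation}

Fix $z,y,\gamma$, and condition on $A$ and on $\gamma$ being open. Then $\ind\{\Gamma_z=\gamma\}g_y(\Ccal)$ is a decreasing function. By \eqref{e:cover}, the sum over $x$ is bounded by an increasing function whose mean is at most $\sum_{w\in\gamma\cup\Lambda}G(w-z)$. By the Harris inequality, the summand in \eqref{e:exit} is therefore at most
\begin{equation}\label{e:summand}
p_{zy}\,\E\big[\ind_A\ind\{\Gamma_z=\gamma\}\,g_y(\Ccal)\big]\sum_{w\in\gamma\cup\Lambda}G(w-z).
\end{equation}
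Decomposing over the values of $\Ccal$ and using Lemma \ref{l:prod}, the expectation in \eqref{e:summand} equals
\[
\mu\big(A,\ \Ccal\text{ finite},\ \Gamma_z=\gamma,\ y\conn\infty\off\Ccal\cup\Lambda\big).
\]
On this event the edge $\{z,y\}$ is closed. Opening it multiplies the measure by $p_{zy}/(1-p_{zy})\ge p_{zy}$, and changes neither $A$ nor $\Gamma_z$. In the new configuration $0\conn\infty$, and every infinite path from the origin traverses this edge from $z$ to $y$. In particular, $\Gamma$ begins with $\gamma$ followed by $y$.

So \eqref{e:summand} is at most
\[
\mu\big(A,\ 0\conn\infty,\ \Gamma\text{ begins with }(\gamma,y)\big)\sum_{w\in\gamma\cup\Lambda}G(w-z).
\]
Summing over $z,y,\gamma$, we arrive at
\[
\frac n2W_n(A)\le\sum_{z\in\Lambda}G(z)h(z)+\sum_{j=0}^{Ln}\mu\Big[\ind_{A\cap\{0\conn\infty\}}\Big(U_j(\Gamma)+\sum_{w\in\Lambda}G(w-\gamma_j)\Big)\Big].
\]
The vertices $\gamma_j$ are distinct and $G$ vanishes at infinity. Hence $\sum_{j\le Ln}G(w-\gamma_j)=o(n)$, uniformly in $\Gamma$. Take $n=2^k/L$ and apply Proposition \ref{p:energy}. \qed

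\section{Gluing by long edges: proof of Proposition \ref{p:ns} under \eqref{CL}}\label{s:CL}

We may split an edge of weight $J$ into two parallel edges of weights $J'$ and $J-J'$, where an edge of weight $j$ is open with probability $1-e^{-j}\le j$. Sampling the two copies from their conditional law given $\omega$ extends $\mu$ to the split graph. Lemmas \ref{l:prod} and \ref{l:BK} hold for this extension, with the same proofs.

Split each edge into parts of weights $J_r$ and
\begin{equation}\label{e:rest}
(J-J_r)(x)\le C(r+|x|)^{-d-\alpha}.
\end{equation}
The BK inequality gives $\chi(p_c)\le\sum_{k\ge0}\chi_r(\chi_r\|J-J_r\|_1)^k$. Since $\chi(p_c)=\infty$, every long-range model satisfies
\begin{equation}\label{e:chir}
\chi_r\ge\|J-J_r\|_1^{-1}\ge cr^\alpha .
\end{equation}
From now on we assume \eqref{CL}. By Markov's inequality, there is $K\ge1$ such that $Q_{Kr}$ carries at least half of the mass of $\tau_r$. Together with \eqref{e:Hut} and \eqref{e:chir}, this gives
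\begin{equation}\label{e:CL2}
\sum_{x\in Q_{Kr}}\tau_r(x)\ge cr^\alpha\qquad\text{and}\qquad\sum_x(1+|x|/r)^d\,\tau_r(x)\le Cr^\alpha .
\end{equation}
Let $\bar h_R(x)$ be the average of $h$ over $x+Q_R$, and write $\bar h_R=\bar h_R(0)$.

\subsection{A common lower bound}

\begin{lemma}[Gluing]\label{l:glue}
There are measures $\Qcal_R$, $R\ge1$, with total masses in $[c,C]$, such that the following holds. For every incipient $\mu$ and every elementary event $A$ on a set $\Lambda\subseteq Q_R$,
\[
\mu(A,\ 0\conn\infty)\ge e^{-|\Lambda|^2R^{-d-\alpha}}\,\Qcal_R(A)\Big(c\,\bar h_R-CR^{\alpha-d}\sum_{z\in\Lambda}h(z)\Big).
\]
\end{lemma}

\begin{proof}
Let $s=\vep R^{-d-\alpha}$ and $M=s^{-1/2}$. The constant $\vep\le1$ will be chosen small, and in particular so that $s\le J(x-y)$ for all distinct $x,y\in Q_R$. From each edge inside $Q_R$ we split off a copy of weight $s$. Let $\omega^1$ be the configuration of these copies and $\omega^0$ that of all other edges. Define
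\[
X=\#\{x\in Q_R:0\conn x\text{ in }\omega^0\},\qquad Y=\#\{y\in Q_R:y\conn\infty\text{ in }\omega^0\}.
\]

\emph{First moments.} For $R\ge K$, the configuration $\omega^0$ dominates the truncated model with $r=R/K$. For $R<K$ we use $X\ge1$. By \eqref{e:CL2} and \eqref{e:Hut},
\[
cR^\alpha\le\E X\le CR^\alpha .
\]
If $y\conn\infty$ in $\omega$ but not in $\omega^0$, an infinite path from $y$ uses an edge of $\omega^1$. By Lemma \ref{l:BK} and \eqref{e:Hut},
\[
\sum_{y\in Q_R}h(y)-\mu[Y]\le s\sum_{y,u,v\in Q_R}\tau(y-u)\,h(v)\le C\vep\sum_{v\in Q_R}h(v).
\]

\emph{Third moments.} We split a tree into disjoint pieces, as in \cite{Hut21}. Any four vertices of a tree, not necessarily distinct, can be grouped into two pairs joined by edge-disjoint paths: take a pairing of minimal total length.

Suppose that $y_1,y_2,y_3$ are connected to infinity in $\omega^0$. They lie in one cluster, since there are no two disjoint infinite paths. Take a finite open tree containing them, and an infinite open path that meets the tree only in its first vertex $u$. Pairing $y_1,y_2,y_3,u$ shows that $\{y_i\conn\infty\}\circ\{y_j\conn y_k\}$ occurs in $\omega^0$ for one of the three choices of $i$. By Lemma \ref{l:BK} and \eqref{e:Hut},
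\[
\mu[Y^3]\le3\mu[Y]\sum_{u,v\in Q_R}\tau(u-v)\le C\vep M^2\mu[Y].
\]
The same argument with $u=0$ gives $\E X^3\le C\vep M^2\,\E X$. Since $t\wedge M\ge t-t^3/M^2$ for $t\ge0$, we can fix $\vep$ so small that
\begin{equation}\label{e:trunc}
\E[X\wedge M]\ge\tfrac12\E X\qquad\text{and}\qquad\mu[Y\wedge M]\ge\tfrac14\sum_{y\in Q_R}h(y).
\end{equation}
We define
\[
\Qcal_R(A)=R^{-\alpha}\,\E\big[\ind\{\omega^0\in A\}\,(X\wedge M)\big].
\]
These measures do not depend on $\mu$, and their total masses lie in $[c,C]$.

\emph{Gluing.} Let $Y'$ count the $y\in Q_R$ that are connected to infinity in $\omega^0$ off $\Lambda$. By Lemma \ref{l:BK} and \eqref{e:Hut},
\begin{equation}\label{e:Yprime}
\mu[Y-Y']\le\sum_{y\in Q_R}\sum_{z\in\Lambda}\tau(y-z)h(z)\le CR^\alpha\sum_{z\in\Lambda}h(z).
\end{equation}
Condition on $\omega^0$, and suppose that $\omega^0\in A$. With probability at least $e^{-s|\Lambda|^2}$, no edge of $\omega^1$ inside $\Lambda$ is open, and then $\omega\in A$. Either $0\conn\infty$ already holds in $\omega^0$, or there are $XY'$ distinct edges of $\omega^1$, none inside $\Lambda$, each of which would create this connection. So, independently, $0\conn\infty$ with probability at least
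\[
1-e^{-sXY'}\ge\tfrac s2\,(X\wedge M)(Y'\wedge M).
\]
The variable $Y'$ does not depend on the edges inside $\Lambda$. We fix these edges and apply the Harris inequality of Lemma \ref{l:BK} to the others. This gives
\[
\mu(A,\ 0\conn\infty)\ge\tfrac s2\,e^{-s|\Lambda|^2}\,R^\alpha\Qcal_R(A)\,\mu[Y'\wedge M].
\]
The lemma follows from \eqref{e:trunc} and \eqref{e:Yprime}.
\end{proof}

\subsection{A mean value inequality}

\begin{lemma}\label{l:mean}
Every incipient measure satisfies $\bar h_r\ge c\,h(0)$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Lemma \ref{l:glue} with $\Lambda=\varnothing$, applied to translates of $\mu$, gives $h(x)\ge c\bar h_R(x)$ for all $x$ and $R$. If $R\ge r$ and $x\in Q_r$, then $Q_R\subseteq x+Q_{2R}$, so $h(x)\ge c\bar h_{2R}(x)\ge c'\bar h_R$. Averaging over $x\in Q_r$ gives
\begin{equation}\label{e:super}
\bar h_R\le C\bar h_r\qquad\text{for }R\ge r .
\end{equation}

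Split each edge into parts of weights $J_r$ and $J-J_r$. By Lemma \ref{l:BK}, the event that the $J_r$-edges contain an infinite path from the origin has measure at most $\sum_{|x|>R}\tau_r(x)h(x)$, for every $R$. This tends to zero as $R\to\infty$. Indeed, $h$ grows polynomially, while $\tau_r$ decays exponentially because the truncated model has finite range and finite susceptibility \cite{Gri}. So an infinite path from the origin has a first edge of the other kind, and
\[
h(0)\le\sum_{x,y}\tau_r(x)\,(J-J_r)(y-x)\,h(y).
\]
Fix $x$ and put $\rho=2(r+|x|)$. We use \eqref{e:rest} and \eqref{e:super}. The sum over $|y|\le\rho$ of $(J-J_r)(y-x)h(y)$ is at most $Cr^{-d-\alpha}\rho^d\,\bar h_r$. Summing over dyadic annuli, the sum over $|y|>\rho$ is at most $C\rho^{-\alpha}\bar h_r$. Hence, by \eqref{e:CL2},
\[
h(0)\le C\,\bar h_r\,r^{-\alpha}\sum_x(1+|x|/r)^d\,\tau_r(x)\le C\bar h_r .\qedhere
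\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ns} under \eqref{CL}]
Let $\Qcal\ne0$ be a subsequential weak limit of $\Qcal_R$ as $R\to\infty$. Since $\alpha<d$, Lemmas \ref{l:glue} and \ref{l:mean} give
\[
\mu(A,\ 0\conn\infty)\ge c\,h(0)\,\Qcal(A)
\]
for every incipient $\mu$ and every elementary event $A$, and hence for every event. If $\mu\ne0$, then $h(0)>0$ by \eqref{e:harris}. So every nonzero incipient measure dominates a positive multiple of $\Qcal$, and no two are mutually singular.
\end{proof}

\section{Verification of the conditions: proof of Theorem \ref{th:models}}\label{s:models}

\subsubsection*{Part \textup{(i)}.}
The triangle condition for these models is proved in \cite{FH}, \cite{HS} and \cite{HHS}, respectively.

\subsubsection*{Part \textup{(ii)}.}
Hutchcroft \cite{HutII} proves \eqref{CL} for $\alpha<1$ when $J$ is a regular function of a norm. The following short argument covers all long-range models. For an integer $j\ge1$ and $y\notin Q_j$, let
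\[
\varphi_j(y)=\sum_{x\in Q_j}\P(0\conn x\text{ in }Q_j)\,J_r(y-x),
\]
and let $\varphi_j=0$ on $Q_j$. An edge $\{x,y\}$ leaves $Q_j$ for at most $|x-y|+1$ values of $j$. So by \eqref{e:Hut},
\[
\sum_{j=1}^\ell\|\varphi_j\|_1\le C\ell^\alpha\sum_y(|y|+1)J_r(y)\le C\ell^\alpha r^{1-\alpha}.
\]
Take $\ell=\lceil Kr\rceil$ with $K$ a large constant. Since $\alpha<1$, some $j\le\ell$ has $\|\varphi_j\|_1\le1/2$. The BK inequality gives $\tau_r\le\tau\ind_{Q_j}+\varphi_j*\tau_r$. Iterating,
\[
\tau_r\le\sum_{k\ge0}\varphi_j^{*k}*(\tau\ind_{Q_j}).
\]
The $k$th term has mass at most $C2^{-k}r^\alpha$ and is supported in $Q_{C(k+1)r}$. Thus $\sum_x|x|^d\tau_r(x)\le Cr^{d+\alpha}$, and \eqref{CL} follows from \eqref{e:chir}.

\subsubsection*{Part \textup{(iii)}.}
These kernels $J$ belong to the class studied in \cite{HutI,HutII,HutIII}. The cut-off kernel used there at radius $r'$ is our $J_r$, for some $r\asymp r'$. For $\alpha=d/3<2$, condition \eqref{CL} is stated in \cite[Section II.1.1]{HutII} as a consequence of \cite{HutI,HutIII}.

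For $\alpha<d/3$, it is proved in \cite{HutI} that $\chi_r\le Cr^\alpha$. We deduce \eqref{T}. Write $\tau=\sum_{k\ge0}f_k$, where $f_0=\tau_1$ and $f_k=\tau_{2^k}-\tau_{2^{k-1}}\ge0$. Then $\|f_k\|_1\le C2^{k\alpha}$. Since $J_{2r}-J_r\le r^{-d-\alpha}$, the BK inequality gives $\tau_{2r}-\tau_r\le r^{-d-\alpha}\chi_{2r}^2$, so $\|f_k\|_\infty\le C2^{k(\alpha-d)}$. Therefore
\[
\nabla\le6\sum_{i\le j\le k}\|f_i\|_1\|f_j\|_1\|f_k\|_\infty\le C\sum_{k\ge0}2^{k(3\alpha-d)}<\infty .
\]
This completes the proof of Theorem \ref{th:models}. \qed

\end{document}
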